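\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Dimension-free estimates for radial multipliers]{$L^p$ norms of radial Fourier multipliers and a characterization of dimension-free estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we characterize the sequences of radial Fourier multipliers on $\R^d$ which are bounded uniformly for large $d$ in a given open range of $L^p$ spaces. The answer is expressed by the weight
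$$w_{p,d}(u)=\exp\int_0^{|u|}\arcsin\frac{|1-2/p|}{\sqrt{1+4v^2/d^2}}\dd v,$$
which gives the norm of $(-\Delta)^{iu}$ on $L^p(\R^d)$, for all $d$ and $u$, up to a factor $C_p(1+|u|)^{3/4}$. Moreover, we show that testing on radial functions suffices: a bound on radial functions in $L^p$ implies a bound on all of $L^q$, with no loss depending on the dimension, if $1<p<q\leq2$ and $d(1/p-1/q)\geq2$. Under a power size condition on the symbol, it implies such a bound for the maximal operator too. As applications, we prove that a fixed symbol with dimension-free bounds for some $p\ne2$ must be holomorphic, and that the maximal Bochner--Riesz operator of any order $\alpha\geq d|1/p-1/2|+1$ is bounded on $L^p(\R^d)$ by a constant depending only on $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}
In what follows, $\widehat f(\xi)=\int_{\R^d}f(x)e^{-2\pi i\langle x,\xi\rangle}\dd x$ is the {\it Fourier transform}, $L=-\Delta$ is the {\it Laplacian} on $\R^d$, and $S_\phi$ is the open sector $\{\lambda\neq0:|\arg\lambda|<\phi\}$. For $1\leq p<\infty$, let $p'$ be the conjugate exponent and put
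$$\gamma_p=\left|\frac1p-\frac12\right|,\qquad \phi_p=\arcsin(2\gamma_p).$$
Positive constants such as $c_p$, $C_p$ and $C_{p,q}$ depend only on their subscripts, and $C$ is absolute. None of them depends on $d$.

\subsection{Radial multipliers and their maximal operators}
For $m\in L^\infty(0,\infty)$, the {\it radial multiplier operator} $m(L)$ is given by
$$\widehat{m(L)f}(\xi)=m(4\pi^2|\xi|^2)\widehat f(\xi).$$
We write $\|m\|_{p,d}\in[0,\infty]$ for its norm on $L^p(\R^d)$, and $\|m\|^{\rad}_{p,d}$ for its norm on the radial functions in $L^p(\R^d)$. Both norms are unchanged when $m$ is dilated or conjugated, and when $p$ is replaced by $p'$. By interpolation, both are at least $\|m\|_{L^\infty}$. The {\it maximal operator} of $m$ is defined on Schwartz functions by
$$M_m^*f(x)=\sup_{t>0}|m(tL)f(x)|.$$

\subsection{Known norm estimates}
In 1983, Stein \cite{St83} proved that the maximal operator of the averages over balls is bounded on $L^p(\R^d)$, $p>1$, uniformly in $d$. The same holds for spheres once $d$ is large; see \cite{CW} for recent work on these norms.

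A second example comes from the Riesz transforms $R_j$. Mateu and Verdera \cite{MV} bounded the maximal truncation $R_j^*$ by
\begin{equation}\label{MV}
\|R_j^*f\|_{L^p}\leq C(p,d)\|R_jf\|_{L^p},\qquad 1<p<\infty.
\end{equation}
Kucharski and Wr\'obel \cite{KW} wrote the truncations as $M^tR_j$, where the $M^t$ are the dilates of one radial multiplier, and showed that $C(2,d)$ is bounded. Liu, Melentijevi\'c and Zhu \cite{LMZ} found that the kernel of $M^t$ is a probability density, and obtained the constant $(2+1/\sqrt2)^{2/p}$ for $p\geq2$ and $d\geq2$. Kucharski, Wr\'obel and Zienkiewicz \cite{KWZ} proved dimension-free bounds for all $1<p<\infty$ and for Riesz transforms of every order.

For general symbols there are two kinds of results. In a fixed dimension, Garrig\'os and Seeger \cite{GS} characterized boundedness on radial functions for $1<p<2d/(d+1)$. Heo, Nazarov and Seeger \cite{HNS} proved that $\|m\|_{p,d}\leq C(p,d)\|m\|^{\rad}_{p,d}$ for $d\geq4$ and $1<p<2(d-1)/(d+1)$. The constants in these theorems depend on $d$. On the other hand, semigroup theory gives dimension-free bounds for holomorphic symbols. This goes back to Stein \cite{St70}, and Carbonaro and Dragi\v cevi\'c \cite{CD} showed that boundedness in any sector larger than $S_{\phi_p}$ suffices.

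\subsection{Two functions $w_{p,d}$ and $m^\sharp$}
For $1<p<\infty$ and $u\in\R$, let
\begin{equation}\label{weight}
\theta_{p,d}(u)=\arcsin\frac{2\gamma_p}{\sqrt{1+4u^2/d^2}},\qquad
w_{p,d}(u)=\exp\int_0^{|u|}\theta_{p,d}(v)\dd v.
\end{equation}
For fixed $d$, this weight grows like $|u|^{\gamma_pd}$. For fixed $u$, it increases to $e^{\phi_p|u|}$ as $d\to\infty$.

We measure the smoothness of a symbol by its {\it local Mellin transform}
$$\V m(\tau,u)=\int_{\R}m(e^y)e^{-(y-\tau)^2}e^{-iuy}\dd y,$$
and we set
$$m^\sharp(u)=\sup_{\tau\in\R}|\V m(\tau,u)|,\qquad [m]_{p,d}=\sup_{u\in\R}w_{p,d}(u)\,m^\sharp(u).$$
Thus $[m]_{p,d}$ is computed from integrals in one variable, and $d$ enters only through the weight.

\subsection{Motivation}
The examples above lead to a general question: which radial multipliers have dimension-free bounds, and when do their maximal operators have them too? The fixed-dimension theorems do not control the constants. The semigroup theorems give only a sufficient condition, and the symbols of the ball, of the sphere and of $M^t$, which are unbounded in every sector, do not satisfy it.

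We answer this question for arbitrary symbols, which may depend on $d$, up to an arbitrarily small change of the exponent. Expanding multipliers and maximal operators in imaginary powers of $L$ is a method of Cowling and Mauceri \cite{CM} and of Meda \cite{Me}. The new point is that in every dimension it loses at most a fixed power of $u$. Indeed, an upper bound derived from the heat semigroup in complex time and a lower bound derived from radial test functions produce exactly the same weight \eqref{weight}.

\subsection{Main results}
We begin with the imaginary powers. For fixed $d$, their order of growth is $|u|^{\gamma_pd}$ (see \cite{SW}).

\begin{theorem}\label{thm-powers}
For $1<p<\infty$, $d\geq1$ and $u\in\R$, we have
$$c_p\,w_{p,d}(u)\leq\|L^{iu}\|_{L^p(\R^d)\to L^p(\R^d)}\leq C_p(1+|u|)^{3/4}w_{p,d}(u).$$
\end{theorem}

The same weight controls every radial multiplier from both sides.

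\begin{theorem}\label{thm-two}
For $1<p<\infty$, $d\geq1$ and $m\in L^\infty(0,\infty)$, we have
$$c_p[m]_{p,d}\leq\|m\|^{\rad}_{p,d}\leq\|m\|_{p,d}\leq C_p\int_{\R}(1+|u|)^{3/4}w_{p,d}(u)\,m^\sharp(u)\dd u.$$
\end{theorem}

A change of $2/d$ in $1/p$ absorbs the difference between the two ends. This gives the characterization.

\begin{theorem}\label{thm-char}
Let $1<p,q<\infty$ and $d(\gamma_p-\gamma_q)\geq2$. Then
\begin{equation}\label{testing}
\|m\|_{q,d}\leq C_{p,q}[m]_{p,d}\qquad\text{and}\qquad\|m\|_{q,d}\leq C_{p,q}\|m\|^{\rad}_{p,d}.
\end{equation}
Consequently, for $1\leq p_0<2$ and any sequence of bounded symbols $m_d$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\limsup_{d\to\infty}\|m_d\|_{p,d}<\infty$ for every $p\in(p_0,2)$;
\item[(b)] $\limsup_{d\to\infty}\|m_d\|^{\rad}_{p,d}<\infty$ for every $p\in(p_0,2)$;
\item[(c)] $\limsup_{d\to\infty}[m_d]_{p,d}<\infty$ for every $p\in(p_0,2)$.
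\end{enumerate}
\end{theorem}

For a symbol which does not depend on $d$, we obtain a converse to the theorem of Carbonaro and Dragi\v cevi\'c. It is an $L^p$ counterpart of Schoenberg's theorem \cite{Sc} on radial functions which are positive definite in every dimension. For the Ornstein--Uhlenbeck operator, a related necessary condition was proved in \cite{HMM}.

\begin{corollary}\label{cor-hol}
Let $m\in L^\infty(0,\infty)$.
\begin{enumerate}
\item[(i)] Let $1\leq p_0<2$. Then $\sup_d\|m\|_{p,d}<\infty$ for every $p\in(p_0,2)$ if and only if $m$ agrees almost everywhere with a function holomorphic in $S_{\phi_{p_0}}$ and bounded in each smaller sector.
\item[(ii)] Suppose that $m$ vanishes on an interval and $\|m\|_{L^\infty}>0$. If $1<p<\infty$ and $p\neq2$, then $\|m\|_{p,d}\geq ce^{cd}$ for all $d$, with some $c=c(m,p)>0$.
\end{enumerate}
\end{corollary}

In particular, the norm of a fixed smooth radial Littlewood--Paley cutoff grows at least exponentially with $d$ for every $p\neq2$.

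Next, we show that a dimension-free bound for a single operator already implies one for its maximal operator. No assumption is made on the derivatives of the symbol or on the sign of the kernel.

\begin{theorem}\label{thm-max}
Let $1<p,q<\infty$, $d(\gamma_p-\gamma_q)\geq2$ and $0<\delta\leq1$. Suppose that $\|m\|^{\rad}_{p,d}\leq K$ and that, for some $c\in\mathbb C$ and $\lambda_0>0$,
\begin{equation}\label{size}
|m(\lambda)-c|\leq K\Big(\frac{\lambda}{\lambda_0}\Big)^{\delta}\ \text{ for }\lambda\leq\lambda_0,\qquad
|m(\lambda)|\leq K\Big(\frac{\lambda_0}{\lambda}\Big)^{\delta}\ \text{ for }\lambda>\lambda_0.
\end{equation}
Then
$$\|M_m^*f\|_{L^q(\R^d)}\leq C_{p,q,\delta}K\|f\|_{L^q(\R^d)}.$$
\end{theorem}

For instance, the symbol of $M^1$ satisfies \eqref{size} with $\lambda_0=d$, $\delta=1/2$ and an absolute $K$, by the estimates in \cite{KW}, and $M^1$ is a contraction on every $L^p$ by \cite{LMZ}. Theorem \ref{thm-max} turns these two facts into the dimension-free form of \eqref{MV} for all $1<p<\infty$, known from \cite{KWZ}. The finitely many small dimensions are covered by \eqref{MV} itself.

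Finally, we treat the Bochner--Riesz means. They are unbounded on $L^p(\R^d)$ when $\alpha\leq\gamma_pd-1/2$, and our estimate holds within $3/2$ of this index.

\begin{theorem}\label{thm-BR}
Let $1<p<\infty$, $d\geq1$ and $\alpha\geq\gamma_pd+1$. Then
$$\Big\|\sup_{t>0}|(1-tL)_+^{\alpha}f|\Big\|_{L^p(\R^d)}\leq C_p\|f\|_{L^p(\R^d)}.$$
\end{theorem}

\begin{remark}
The number $2$ in the condition $d(\gamma_p-\gamma_q)\geq2$ cannot be replaced by a number less than $1/2$ in Theorem \ref{thm-char}. Indeed, for $d\geq2$ the ball multiplier is bounded on radial functions when $\gamma_pd<1/2$ \cite{He}, and is unbounded on $L^q$ for $q\neq2$ \cite{Fe}. In Theorem \ref{thm-max} it cannot be replaced by a number less than $1$, because the spherical maximal operator is unbounded on $L^{d/(d-1)}$. We do not obtain a dimension-free equivalence of norms at a single exponent, and we do not claim that the power $3/4$ is optimal.
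\end{remark}

Section \ref{sec-2} collects the tools, and Section \ref{sec-3} contains the proofs. The two calculations which lead to $w_{p,d}$ are carried out in the Appendix.

\section{Preliminaries}\label{sec-2}
Here we record some facts about the Gamma function, three known theorems and two lemmas.

\subsection{The Gamma function}
Let $c\geq c_0>0$ and $s\in\R$. By Stirling's formula, $\log\Gamma(\zeta)-(\zeta-\frac12)\log\zeta+\zeta$ is bounded for $\re\zeta\geq c_0$. For $\zeta=c+is$, the $s$-derivative of $\re(\zeta\log\zeta-\zeta)$ is $-\arctan(s/c)$. Hence
\begin{equation}\label{stirling}
\frac{|\Gamma(c+is)|}{\Gamma(c)}\asymp\Big(\frac{c}{|c+is|}\Big)^{1/2}\exp\Big(-\int_0^s\arctan\frac vc\dd v\Big),
\end{equation}
with constants depending only on $c_0$. We also have
\begin{equation}\label{digamma}
\begin{split}
|\im(\log\Gamma)'(c+is)|&=\sum_{n\geq0}\frac{|s|}{(n+c)^2+s^2}\leq\frac{1}{2c_0}+\frac\pi2,\\
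|(\log\Gamma)''(c+is)|&\leq\sum_{n\geq0}\frac1{(n+c_0)^2}.
\end{split}
\end{equation}

\subsection{The heat semigroup}
Put $g_kf=\big(\int_0^\infty|(tL)^ke^{-tL}f|^2\dd t/t\big)^{1/2}$. The first two theorems hold for general symmetric diffusion semigroups, so their constants do not depend on $d$.

\begin{known}[{\cite[Chapters III and IV]{St70}}]\label{A}
For $1<p<\infty$,
$$\Big\|\sup_{t>0}|e^{-tL}f|\Big\|_{L^p}+\|g_1f\|_{L^p}+\|g_2f\|_{L^p}\leq C_p\|f\|_{L^p}.$$
\end{known}

\begin{known}[{\cite[Theorem 1 and Proposition 11]{CD}}]\label{B}
Let $1<p<\infty$. Then
$$\|L^{iu}\|_{L^p\to L^p}\leq C_p(1+|u|)^{1/2}e^{\phi_p|u|}.$$
If $\phi_p<\phi\leq\pi/2$ and $m$ is holomorphic in $S_\phi$, then $\|m\|_{p,d}\leq C_{p,\phi}\sup_{S_\phi}|m|$.
\end{known}

\begin{known}[{\cite[Theorem 2.4]{Ep}, \cite[Theorem 4.1]{Li}; see \cite[Section 6.1]{CD2}}]\label{C}
Let $1<p<\infty$ and $\re z>0$. The norm of $e^{-zL}$ on $L^p(\R^d)$ is the supremum of $\|e^{-zL}f\|_{L^p}/\|f\|_{L^p}$ over the Gaussians $f(x)=e^{-|x|^2/(4a)}$ with $\re a>0$.
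\end{known}

Let $Q_t=tLe^{-tL}$. Integrating $\partial_t|Q_tf|^2$ gives $\sup_t|Q_tf|^2\leq2g_1f\,(g_1f+g_2f)$. Therefore Theorem \ref{A} and H\"older's inequality imply, for $2\leq p<\infty$,
\begin{equation}\label{lp}
\int_0^\infty\|Q_tf\|_{L^p}^p\frac{\dd t}t\leq\int_{\R^d}(g_1f)^2\sup_{t>0}|Q_tf|^{p-2}\dd x\leq C_p\|f\|_{L^p}^p.
\end{equation}

\subsection{Two lemmas on the weight}
Both lemmas are proved in the Appendix. The norm in Theorem \ref{C} was evaluated in \cite[Theorem 6.2]{CD2}. We need it in the following form.

\begin{lemma}\label{lem-heat}
Let $1<p<\infty$, $p\neq2$, $u\geq0$, $\theta=\theta_{p,d}(u)$ and $z=-ie^{i\theta}$. Then
$$\|e^{-tzL}\|_{L^p\to L^p}\leq w_{p,d}(u)e^{-u\theta},\qquad t>0.$$
\end{lemma}

\begin{lemma}\label{lem-test}
Let $1<p<2$ and $u\geq0$. There are radial Schwartz functions $f,g$ on $\R^d$ such that $\|f\|_{L^p}\|g\|_{L^{p'}}\leq C_p/w_{p,d}(u)$ and
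$$\int_{\R^d}(m(L)f)\,g\dd x=\V m(0,u)\qquad\text{for every }m\in L^\infty(0,\infty).$$
\end{lemma}

\section{Proofs of the main results}\label{sec-3}
\subsection{Proof of Theorem \ref{thm-powers}}
The case $p=2$ is trivial, and by conjugation we may take $u\geq0$. For $m(\lambda)=\lambda^{iu}$ we have $\V m(0,u)=\sqrt\pi$, so Lemma \ref{lem-test} and duality give the lower bound. For the upper bound we may assume $p>2$.

First, let $u\leq d^{2/3}$. By \eqref{weight}, $0\leq\phi_p-\theta_{p,d}(v)\leq C_pv^2/d^2$. Hence $e^{\phi_pu}\leq C_pw_{p,d}(u)$, and Theorem \ref{B} gives the result.

Now let $u>d^{2/3}$, so that $u>1$. Put
$$\theta=\theta_{p,d}(u),\quad z=-ie^{i\theta},\quad N=w_{p,d}(u)e^{-u\theta},\quad a=\frac1u,\quad b=\frac{3d}{\sin\theta}.$$
Then $\re z=\sin\theta$, and $N\geq1$ because $\theta_{p,d}$ decreases on $[0,\infty)$. Since $d\leq u^{3/2}$ and $1/\sin\theta\leq C_pu$, we have
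\begin{equation}\label{logs}
1\leq\log(b/a)\leq C_pu^{1/2}.
\end{equation}
The main step is to show that, for Schwartz functions $f$,
\begin{equation}\label{square}
\Big\|\Big(\int_0^\infty|e^{-t(z+a)L}Q_{at}f|^2\frac{\dd t}t\Big)^{1/2}\Big\|_{L^p}\leq C_pN\sqrt{\log(b/a)}\,\|f\|_{L^p}.
\end{equation}
In a fixed dimension, Carbery \cite{Ca} and Seeger \cite{Se} combined estimates at single scales with such a logarithmic loss, by Calder\'on--Zygmund theory. We use instead the increments of a maximal function, in the spirit of Davis \cite{Dv}, and the weighted energy method of Davies \cite{Da}.

Let $r=(p/2)'$, and take $v\geq0$ with $\|v\|_{L^r}=1$. Define
$$W_t=\sup_{s>t}e^{-sL}v,\qquad t\geq0.$$
These functions decrease with $t$, and they are positive and bounded for $t>0$. By Theorem \ref{A}, $\|W_0\|_{L^r}\leq C_p$.

For $\eta>0$, we have $|x+y|^2\leq(1+\eta)(|x|^2+|y|^2/\eta)$. So the heat kernel $h_s(x)=(4\pi s)^{-d/2}e^{-|x|^2/(4s)}$ satisfies
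$$h_s(x)\leq\exp\Big(\frac{\eta d}2+\frac{|y|^2}{4\eta s}\Big)h_{(1+\eta)s}(x+y).$$
Convolve with $v$, take the supremum over $s>t$ and minimize in $\eta$. This gives $W_t(x)\leq e^{|y|\sqrt{d/(2t)}}W_t(x+y)$, and hence
\begin{equation}\label{loglip}
|\nabla W_t|\leq\sqrt{d/(2t)}\;W_t\qquad\text{almost everywhere}.
\end{equation}

Fix $t>0$, and let $\varphi_\tau=e^{-\tau zL}Q_{at}f$ and $\kappa=\sqrt{d/(2bt)}$. Integration by parts and \eqref{loglip} yield
\begin{align*}
\frac{\mathrm d}{\mathrm d\tau}\int|\varphi_\tau|^2W_{bt}\dd x
&\leq\int\big(-2\sin\theta\,|\nabla\varphi_\tau|^2+2\kappa|\varphi_\tau||\nabla\varphi_\tau|\big)W_{bt}\dd x\\
&\leq\frac{\kappa^2}{2\sin\theta}\int|\varphi_\tau|^2W_{bt}\dd x.
\end{align*}
Our choice of $b$ gives $t\kappa^2/(2\sin\theta)=1/12$. Thus $F_t=e^{-tzL}Q_{at}f$ satisfies
$$\int|F_t|^2W_{bt}\dd x\leq2\int|Q_{at}f|^2W_0\dd x.$$
Integrating in $t$ and using Theorem \ref{A}, we get
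\begin{equation}\label{part1}
\int_0^\infty\!\!\int|F_t|^2W_{bt}\dd x\frac{\dd t}t\leq2\int(g_1f)^2W_0\dd x\leq C_p\|f\|_{L^p}^2.
\end{equation}

Since $W_t$ decreases with $t$, we have pointwise
$$\int_0^\infty(W_{at}-W_{bt})^r\frac{\dd t}t\leq\int_0^\infty(W_{at}^r-W_{bt}^r)\frac{\dd t}t\leq\log(b/a)\,W_0^r.$$
Lemma \ref{lem-heat} gives $\|F_t\|_{L^p}\leq N\|Q_{at}f\|_{L^p}$. By H\"older's inequality in $(x,t)$ and \eqref{lp},
\begin{equation}\label{part2}
\int_0^\infty\!\!\int|F_t|^2(W_{at}-W_{bt})\dd x\frac{\dd t}t\leq C_pN^2\big(\log(b/a)\big)^{1/r}\|f\|_{L^p}^2.
\end{equation}
Finally, Jensen's inequality gives
$$\int|e^{-atL}F_t|^2v\dd x\leq\int|F_t|^2e^{-atL}v\dd x\leq\int|F_t|^2W_{at}\dd x.$$
Adding \eqref{part1} and \eqref{part2} and taking the supremum over $v$, we obtain \eqref{square}.

To finish, let $\zeta=z+3a$. For $\lambda>0$, Euler's integral reads
$$\lambda^{iu}=\frac{\zeta^{2-iu}}{\Gamma(2-iu)}\int_0^\infty t^{-iu}(t\lambda)^2e^{-\zeta t\lambda}\frac{\dd t}t.$$
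Thus, for Schwartz functions $f$ and $g$,
\begin{equation}\label{bilinear}
\int(L^{iu}f)\,g\dd x=\frac{\zeta^{2-iu}}{a^2\Gamma(2-iu)}\int_0^\infty t^{-iu}\int\big(e^{-t(z+a)L}Q_{at}f\big)\,Q_{at}g\dd x\frac{\dd t}t.
\end{equation}
All points of the segment from $z$ to $\zeta$ have modulus between $1$ and $4$, so $\arg\zeta\leq\theta-\pi/2+3/u$. Also $|\Gamma(2-iu)|\geq C^{-1}u^{3/2}e^{-\pi u/2}$. Hence the coefficient in \eqref{bilinear} has modulus at most $Cu^{1/2}e^{u\theta}$. By the Cauchy--Schwarz inequality in $t$, H\"older's inequality in $x$, \eqref{square}, \eqref{logs} and Theorem \ref{A},
$$\Big|\int(L^{iu}f)\,g\dd x\Big|\leq C_pu^{3/4}e^{u\theta}N\|f\|_{L^p}\|g\|_{L^{p'}}.$$
Since $e^{u\theta}N=w_{p,d}(u)$, the theorem follows.
\qed

\subsection{Proof of Theorem \ref{thm-two}}
The first inequality is trivial for $p=2$, and by duality we may assume $p<2$. Lemma \ref{lem-test} gives $w_{p,d}(u)|\V m(0,u)|\leq C_p\|m\|^{\rad}_{p,d}$ for $u\geq0$. Applying this to $m(e^\tau\,\cdot)$ and to its conjugate, we get the same bound for $\V m(\tau,u)$ for all real $\tau$ and $u$.

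For the last inequality, suppose that the integral is finite. Then $m^\sharp\in L^1(\R)$. By Fourier inversion, $m$ has a continuous representative, and
\begin{equation}\label{inversion}
m(e^y)=\frac{e^{(y-\tau)^2}}{2\pi}\int_{\R}\V m(\tau,u)e^{iuy}\dd u,\qquad y,\tau\in\R.
\end{equation}
Taking $\tau=y=\log\lambda$, we obtain
$$m(\lambda)=\frac1{2\pi}\int_{\R}n_u(\lambda)\lambda^{iu}\dd u,\qquad n_u(\lambda)=\V m(\log\lambda,u).$$
The function $\V m(\cdot,u)$ is entire, and its definition shows that
$$|\V m(\tau+i\sigma,u)|=e^{\sigma^2}|\V m(\tau,u-2\sigma)|.$$
In particular, it is bounded in the strip $|\sigma|\leq\pi/2$. By the maximum principle in this strip and Theorem \ref{B},
$$\|n_u\|_{p,d}\leq C_p\sup_{S_{\pi/2}}|n_u|\leq C_p\big(m^\sharp(u-\pi)+m^\sharp(u+\pi)\big).$$
Now apply Theorem \ref{thm-powers} and integrate in $u$. This proves the inequality, because $(1+|u|)^{3/4}w_{p,d}(u)$ changes by at most an absolute factor when $u$ is shifted by $\pm\pi$.
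\qed

\subsection{Proof of Theorem \ref{thm-char}}
Let $\varepsilon=\gamma_p-\gamma_q$. Since the derivative of $\arcsin$ is at least $1$,
\begin{equation}\label{anglegap}
\theta_{p,d}(v)-\theta_{q,d}(v)\geq\frac{2\varepsilon}{\sqrt{1+4v^2/d^2}}\geq\frac{2\varepsilon}{1+2|v|/d}.
\end{equation}
We integrate and use Bernoulli's inequality with the exponent $\varepsilon d/2\geq1$:
\begin{equation}\label{ratio}
\frac{w_{p,d}(u)}{w_{q,d}(u)}\geq\Big(1+\frac{2|u|}d\Big)^{\varepsilon d}\geq(1+\varepsilon|u|)^2.
\end{equation}
By Theorem \ref{thm-two} with the exponent $q$,
$$\|m\|_{q,d}\leq C_q[m]_{p,d}\int_{\R}\frac{(1+|u|)^{3/4}}{(1+\varepsilon|u|)^2}\dd u\leq C_{p,q}[m]_{p,d}.$$
Together with the first inequality of Theorem \ref{thm-two}, this gives \eqref{testing}.

Theorem \ref{thm-two} also shows that (a) implies (b) and that (b) implies (c). Assume (c), and let $q\in(p_0,2)$. Choose $p\in(p_0,q)$. Then \eqref{testing} applies for all large $d$, and (a) follows.
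\qed

\subsection{Proof of Corollary \ref{cor-hol}}
(i) The sufficiency is Theorem \ref{B}. Conversely, suppose that $K=\sup_d\|m\|_{p,d}<\infty$. Letting $d\to\infty$ in Theorem \ref{thm-two}, we get $m^\sharp(u)\leq C_pKe^{-\phi_p|u|}$. So the right side of \eqref{inversion} is holomorphic for $|\im y|<\phi_p$, and it does not depend on $\tau$ by the identity theorem. The choice $\tau=\re y$ shows that it is bounded in every smaller strip. Now let $p$ decrease to $p_0$.

(ii) Write $\gamma=\gamma_p$ and $K=\|m\|_{p,d}\geq\|m\|_{L^\infty}$. We may assume that $K<\infty$ and $\gamma d\geq2$. Using \eqref{inversion} with $\tau=0$, write $F(y)=m(e^y)e^{-y^2}$ as $F_0+F_1$, where $F_0$ is the contribution of $|u|\leq d$. In this range $w_{p,d}(u)\geq e^{\gamma|u|/2}$, so $F_0$ is holomorphic and bounded by $C_pK$ in the strip $|\im y|<\gamma/4$. By \eqref{ratio} with $q=2$, on the real line we have
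$$|F_1|\leq C_pK\int_d^\infty\Big(1+\frac{2u}d\Big)^{-\gamma d}\dd u\leq C_pK\,3^{-\gamma d}.$$
Fix compact intervals $I$ and $J$ such that $F=0$ on $I$ and $\|F\|_{L^\infty(J)}>0$. Then $|F_0|\leq C_pK3^{-\gamma d}$ on $I$. The two-constants theorem in the strip slit along $I$ gives $|F_0|\leq C_pK3^{-\eta\gamma d}$ on $J$, where $\eta\in(0,1]$ depends only on $I$, $J$ and $p$. Hence $\|F\|_{L^\infty(J)}\leq C_pK3^{-\eta\gamma d}$, as required.
\qed

\subsection{Proof of Theorem \ref{thm-max}}
Suppose first that a symbol has the form
\begin{equation}\label{mellin}
m(\lambda)=ce^{-\beta\lambda}+\int_{\R}\mu(u)\lambda^{iu}\dd u,\qquad\beta>0,\quad\mu\in L^1(\R).
\end{equation}
Since $|t^{iu}|=1$, we have pointwise
$$M_m^*f\leq|c|\sup_{t>0}|e^{-tL}f|+\int_{\R}|\mu(u)||L^{iu}f|\dd u.$$
Theorems \ref{A} and \ref{thm-powers} then give
\begin{equation}\label{maxbound}
\|M_m^*f\|_{L^q}\leq C_q\Big(|c|+\int_{\R}(1+|u|)^{3/4}w_{q,d}(u)|\mu(u)|\dd u\Big)\|f\|_{L^q}.
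\end{equation}

Now let $m$ be as in the theorem. By scaling, we may take $K=\lambda_0=1$. Then $|c|\leq\|m\|_{L^\infty}\leq1$, and $m_0(\lambda)=m(\lambda)-ce^{-\lambda}$ satisfies
$$\|m_0\|^{\rad}_{p,d}\leq2,\qquad|m_0(e^y)|\leq2e^{-\delta|y|}.$$
By Theorem \ref{thm-two} and the definition of $\V$,
$$|\V m_0(\tau,u)|\leq C_p\min\big\{w_{p,d}(u)^{-1},\,e^{-\delta|\tau|}\big\}.$$
Therefore the function
$$\mu(u)=\frac1{2\pi}\int_{\R}m_0(e^y)e^{-iuy}\dd y=\frac1{2\pi^{3/2}}\int_{\R}\V m_0(\tau,u)\dd\tau$$
satisfies $|\mu(u)|\leq C_{p,\delta}(1+\log w_{p,d}(u))/w_{p,d}(u)$.

Let $\varepsilon=\gamma_p-\gamma_q$ and $X=w_{p,d}(u)/w_{q,d}(u)\geq1$. Since $\theta_{p,d}(v)\leq\frac\pi2(1+4v^2/d^2)^{-1/2}$, it follows from \eqref{anglegap} that $\log w_{p,d}(u)\leq\frac{\pi}{4\varepsilon}\log X$. By \eqref{ratio},
$$w_{q,d}(u)|\mu(u)|\leq C_{p,q,\delta}X^{-9/10}\leq C_{p,q,\delta}(1+\varepsilon|u|)^{-9/5}.$$
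Thus $\mu\in L^1(\R)$, and \eqref{mellin} holds almost everywhere with $\beta=1$. As $9/5-3/4>1$, the result follows from \eqref{maxbound}.
\qed

\subsection{Proof of Theorem \ref{thm-BR}}
Put $\sigma=\gamma_pd$, $\beta=\alpha+1\geq\sigma+2$ and $m_0(\lambda)=(1-\lambda)_+^\alpha-e^{-\beta\lambda}$. Define $\mu$ from $m_0$ as in the previous proof. Since $|m_0(\lambda)|\leq\min\{\beta\lambda,e^{-\beta\lambda/2}\}$, we have $|\mu|\leq C$. The Beta and Gamma integrals give
$$\mu(u)=\frac{\Gamma(-iu)}{2\pi}\Big(\frac{\Gamma(\beta)}{\Gamma(\beta-iu)}-\beta^{iu}\Big),\qquad u\neq0.$$
The function $|\mu|$ is even, and $|\Gamma(-iu)|\leq Cu^{-1/2}e^{-\pi u/2}$ for $u\geq1$. So \eqref{stirling} yields, for all $u\geq0$,
$$w_{p,d}(u)|\mu(u)|\leq C\exp\Big(-\int_0^uD(v)\dd v\Big),\qquad D(v)=\arctan\frac\beta v-\theta_{p,d}(v).$$

If $p\neq2$, then $\tan\theta_{p,d}(v)=\sigma(v^2+\sigma^2\cot^2\phi_p)^{-1/2}$. For $x=v/\sigma\in(0,1]$, this gives
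$$D(v)\geq\operatorname{arccot}x-\operatorname{arccot}\sqrt{x^2+\cot^2\phi_p}\geq c_p.$$
If $p=2$, then $\sigma=0$ and this range is empty. For all $p$ and all $v>0$, we have
$$D(v)\geq\arctan\frac{\sigma+2}v-\arctan\frac\sigma v\geq\frac{2v}{v^2+(\sigma+2)^2}.$$
It follows that $\exp(-\int_0^uD)\leq e^{-c_pu}$ for $u\leq\sigma$, while for $u>\sigma$,
$$\exp\Big(-\int_0^uD(v)\dd v\Big)\leq e^{-c_p\sigma}\frac{\sigma^2+(\sigma+2)^2}{u^2+(\sigma+2)^2}\leq\frac{C_p}{1+u^2}.$$
In both cases $w_{p,d}(u)|\mu(u)|\leq C_p/(1+u^2)$. Hence $(1-\lambda)_+^\alpha$ has the form \eqref{mellin} with $c=1$, and \eqref{maxbound} with $q=p$ proves the theorem.
\qed

\section{Appendix}\label{sec-4}
In this section $1<p<2$. We write
$$A=\frac d{2p},\qquad B=\frac d{2p'},\qquad\psi(s)=\arctan\frac sB-\arctan\frac sA.$$
Then $A+B=d/2$, $A-B=\gamma_pd$, $B/A=p-1$ and $A>B\geq1/(2p')$.

\subsection{Another formula for $w_{p,d}$}
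The function $\psi$ is odd, and for $s>0$,
$$\tan\psi(s)=\frac{A-B}{s+AB/s}.$$
Given $u\geq0$, let $s_u>0$ solve $s_u(s_u+u)=AB$. At both $s=s_u$ and $s=s_u+u$ the denominator equals $\sqrt{u^2+4AB}$, so $\sin\psi(s)=(A-B)/\sqrt{u^2+(A+B)^2}$ there. Thus
$$\psi(s_u)=\psi(s_u+u)=\theta_{p,d}(u),\qquad\{s\in\R:\psi(s)\geq\theta_{p,d}(u)\}=[s_u,s_u+u].$$
In particular, the $u$-derivative of $\int_{s_u}^{s_u+u}\psi$ is $\theta_{p,d}(u)$. We conclude that
\begin{equation}\label{key}
\log w_{p,d}(u)=\int_{s_u}^{s_u+u}\psi(s)\dd s=u\,\theta_{p,d}(u)+\int_{\R}\big(\psi(s)-\theta_{p,d}(u)\big)_+\dd s.
\end{equation}

\subsection{Proof of Lemma \ref{lem-heat}}
By duality it suffices to consider $p<2$. By Theorem \ref{C}, we need only test on $f(x)=e^{-|x|^2/(4a)}$. With $b=a+tz$, we have $e^{-tzL}f(x)=(a/b)^{d/2}e^{-|x|^2/(4b)}$. Write $a=-i|a|e^{i\alpha}$ and $b=-i|b|e^{i\beta}$, where $\alpha,\beta\in(0,\pi)$. Since $\|f\|_{L^p}=(4\pi|a|/(p\sin\alpha))^A$, we get
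$$\Lambda:=\frac{\|e^{-tzL}f\|_{L^p}}{\|f\|_{L^p}}=\Big(\frac{|a|}{|b|}\Big)^B\Big(\frac{\sin\alpha}{\sin\beta}\Big)^A.$$

If $\alpha\leq\theta$, then $\alpha\leq\beta\leq\theta<\pi/2$ and $|b|\geq|a|$. So $\Lambda\leq1\leq w_{p,d}(u)e^{-u\theta}$.

If $\alpha>\theta$, then $\theta<\beta<\alpha$ and $|a|\sin(\alpha-\theta)=|b|\sin(\beta-\theta)$. Therefore
$$\log\Lambda=\int_\beta^\alpha\big(A\cot\varphi-B\cot(\varphi-\theta)\big)\dd\varphi\leq\int_\theta^\pi\big(A\cot\varphi-B\cot(\varphi-\theta)\big)_+\dd\varphi.$$
The last integral is the area of the set of $(s,\varphi)\in\R\times(\theta,\pi)$ for which $B\cot(\varphi-\theta)<s<A\cot\varphi$. This condition is equivalent to
$$\theta+\frac\pi2-\arctan\frac sB<\varphi<\frac\pi2-\arctan\frac sA.$$
Integrating first in $\varphi$, we find that the area equals $\int_{\R}(\psi(s)-\theta)_+\dd s$. By \eqref{key}, this is $\log w_{p,d}(u)-u\theta$.
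\qed

\subsection{Proof of Lemma \ref{lem-test}}
After a dilation, it is enough to prove the lemma with $m(L/4\pi)$ in place of $m(L)$. Put $\rho=\pi|x|^2$ and $\lambda=\pi|\xi|^2$, so that this operator has the symbol $m(\lambda)$. In these variables,
\begin{equation}\label{polar}
\int_{\R^d}F(\rho)\dd x=\frac1{\Gamma(d/2)}\int_0^\infty F(\rho)\rho^{d/2}\frac{\dd\rho}\rho.
\end{equation}
For $0<\re\zeta<d/2$, the inverse Fourier transform of $\lambda^{-\zeta}$ is $\frac{\Gamma(d/2-\zeta)}{\Gamma(\zeta)}\rho^{\zeta-d/2}$.

Let $s=s_u$, and define the radial Schwartz functions $f$ and $g$ by
$$\widehat f=\lambda^{-B+is}e^{-(\log\lambda)^2/2},\qquad\widehat g=\Gamma(d/2)\,\lambda^{-A-i(s+u)}e^{-(\log\lambda)^2/2}.$$
By Plancherel's theorem and \eqref{polar},
$$\int_{\R^d}(m(L/4\pi)f)\,g\dd x=\int_0^\infty m(\lambda)\lambda^{-iu}e^{-(\log\lambda)^2}\frac{\dd\lambda}\lambda=\V m(0,u).$$

It remains to estimate the norms. Let $G(\sigma)=\Gamma(A+i\sigma)/\Gamma(B-i\sigma)$. By \eqref{digamma}, both $\re(\log G)'$ and $(\log G)''$ are bounded on $\R$ by $C_p$. Hence, with $y_0=\im(\log G)'(s)$, we can write $G(s+v)=G(s)e^{iy_0v+E(v)}$, where
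$$|\re E(v)|\leq C_p|v|,\qquad|E'(v)|\leq C_p(1+|v|),\qquad|E''(v)|\leq C_p.$$
We expand $e^{-(\log\lambda)^2/2}=(2\pi)^{-1/2}\int_\R e^{-v^2/2}\lambda^{iv}\dd v$ and invert the Fourier transform under the integral, in the sense of tempered distributions. This gives
$$f(x)=\frac{G(s)\rho^{-A-is}}{\sqrt{2\pi}}\int_{\R}e^{-v^2/2+E(v)}e^{iv(y_0-\log\rho)}\dd v.$$
The function $e^{-v^2/2+E(v)}$ and its second derivative have $L^1$ norms at most $C_p$. Therefore
$$|f(x)|\leq\frac{C_p|G(s)|\,\rho^{-A}}{1+(y_0-\log\rho)^2}.$$
Since $Ap=d/2$, formula \eqref{polar} gives $\|f\|_{L^p}\leq C_p\Gamma(d/2)^{-1/p}|G(s)|$.

The inverse Fourier transform of $\lambda^{-A-i\sigma}$ is $G(\sigma)^{-1}\rho^{-B+i\sigma}$, and $Bp'=d/2$. The same argument, applied to $1/G$ at the point $s+u$, gives
$$\|g\|_{L^{p'}}\leq C_p\Gamma(d/2)^{1-1/p'}|G(s+u)|^{-1}.$$
Finally, $p-1\leq|B+i\sigma|/|A+i\sigma|\leq1$ for all real $\sigma$. By \eqref{stirling} and \eqref{key},
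$$\|f\|_{L^p}\|g\|_{L^{p'}}\leq C_p\frac{|G(s)|}{|G(s+u)|}\leq C_p\exp\Big(-\int_s^{s+u}\psi(\sigma)\dd\sigma\Big)=\frac{C_p}{w_{p,d}(u)},$$
and the lemma is proved.
\qed

\end{document}
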